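\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,shuffle}
\usepackage[margin=22truemm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fP}{\mathfrak{P}}
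\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Lm}{L^{\mathfrak m}}
\newcommand{\La}{L^{\mathfrak a}}
\newcommand{\dec}{\Delta_{\mathrm{dec}}}
\newcommand{\sh}{\mathbin{\shuffle}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Li}{Li}

\title{Multiple polylogarithms with deconcatenation coaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the multiple polylogarithms in one variable whose motivic coaction
is the deconcatenation of words. We show that they are counted by
$(1-T^2)/(1-T-T^2)^2$, and that their values at $1$, at $1/2$ and at a
primitive sixth root of unity give all motivic multiple zeta values, Euler
sums and multiple Deligne values. One canonical subalgebra maps
isomorphically onto each of the last two algebras, which are therefore
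canonically isomorphic. The proof reduces the Galois action on the pro-$2$
fundamental group modulo $2$. As an application, all motivic derivations of
these two algebras are Lie polynomials in two derivations of weight one.
\end{abstract}

\maketitle

\section{Introduction}

For integers $k_1,\dots,k_r\geq1$, consider the multiple polylogarithm
\begin{align*}
 \Li_{k_1,\dots,k_r}(z)=\sum_{0<n_1<\cdots<n_r}
 \frac{z^{n_r}}{n_1^{k_1}\cdots n_r^{k_r}}.
\end{align*}
Its convergent values at $z=1$ are the multiple zeta values. At $z=1/2$ one
gets Euler sums, and at $z=\xi\coloneqq e^{\pi i/3}$ one gets what
Broadhurst \cite{Broadhurst-MDV} calls multiple Deligne values. We label
the three cases by their level $N$:
\begin{align*}
 \begin{array}{c|c|c|c|c}
 N&z_N&\cO_N&E_N&t_N\\\hline
 1&1&\ZZ&\{3,5,7,\dots\}&\zeta^{\mathfrak m}(2)\\
 2&1/2&\ZZ[1/2]&\{1,3,5,\dots\}&\zeta^{\mathfrak m}(2)\\
 6&\xi&\ZZ[\xi]&\{2,3,4,\dots\}&(2\pi i)^{\mathfrak m}
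 \end{array}
\end{align*}
Let $\cH_N$ be the algebra of effective motivic periods of mixed Tate
motives over $\cO_N$, where for $N=1,2$ we only take the real ones. The
Hopf algebra $\cA_N=\cH_N/t_N\cH_N$ coacts by
$\Delta\colon\cH_N\to\cA_N\otimes\cH_N$, and by \cite{DG} there are
noncanonical graded isomorphisms
\begin{align}\label{eq:alphabet}
 \cA_N\cong\QQ\langle f_k\mid k\in E_N\rangle_{\sh},
 \qquad
 \cH_N\cong\cA_N\otimes\QQ[t_N].
\end{align}
They turn the product into the shuffle product and the coaction into
deconcatenation. Brown \cite{Brown} proved for $N=1$, and Deligne
\cite{Deligne} for $N=2,6$, that $\cH_N$ is generated by motivic multiple
polylogarithms. Both $\cH_2$ and $\cH_6$ have the Hilbert series
$1/(1-T-T^2)$, in agreement with the Fibonacci numbers found by Broadhurst
\cite{Broadhurst-Euler,Broadhurst-MDV}, although their alphabets are
different.

One would like to see \eqref{eq:alphabet} on actual integrals. Bachmann
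\cite{Bachmann} showed that the shifted log-sine integrals of Umezawa
\cite{Umezawa} define an algebra homomorphism from the $f$-alphabet to
multiple zeta values. He also found an algebra of words with Fibonacci
dimensions which maps to $\cH_6$. Another model is due to Chapoton
\cite{Chapoton}. These constructions are designed for the product and not
for the coaction. For instance, Bachmann's map sends the primitive element
$f_5$ to $-\frac{29}{9}\zeta(5)+2\zeta(2)\zeta(3)$. In this paper, we ask
for iterated integrals on which \emph{both} structures are the naive ones,
and we prove that there are enough of them to obtain all of $\cH_N$.

Let $\fH=\QQ\langle x,y\rangle$ be the shuffle algebra on $x=dz/z$ and
$y=dz/(1-z)$, with deconcatenation $\dec w=\sum w_{(1)}\otimes w_{(2)}$. Let
$L(w;z)$ be the iterated integral of $w$ from the tangent vector $1$ at $0$
to $z$, the first letter being the outermost integration. Thus
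$L(x;z)=\log z$ and
$L(x^{k_r-1}y\cdots x^{k_1-1}y;z)=\Li_{k_1,\dots,k_r}(z)$. We use principal
branches, and the tangent vector $-1$ at $z=1$. The motivic lift is
$\Lm(w;z_N)\in\cH_N$, and $\La(w;z_N)$ is its image in $\cA_N$. We will also
need $\La(w;-1)\in\cA_2$. Goncharov's formula \cite{Goncharov} can be written
as (cf.\ \cite{Frost})
\begin{align}\label{eq:coaction}
 \Delta\Lm(w;z)=\sum\bigl(\La(w_{(1)};z)\otimes1\bigr)\cdot
 \bigl(\operatorname{id}\otimes\Lm(\,\cdot\,;z)\bigr)(\Delta_0w_{(2)}).
\end{align}
Here $\Delta_0\colon\fH\to\cA_1\otimes\fH$ is the coaction on the fundamental
group based at $0$. It does not depend on $z$, and it is responsible for the
multiple zeta values in \eqref{eq:coaction}. We call $w\in\fH$ \emph{split}
if these cancel, i.e., if
\begin{align}\label{eq:split}
 \sum w_{(1)}\otimes\Delta_0w_{(2)}=\sum w_{(1)}\otimes1\otimes w_{(2)}.
\end{align}
For split $w$ and every $z$, we then have
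\begin{align}\label{eq:dec}
 \Delta\Lm(w;z)=\sum\La(w_{(1)};z)\otimes\Lm(w_{(2)};z).
\end{align}
Let $\fP$ be the space of split elements, and set
\begin{align*}
 \fF=\Bigl\{w\in\fP\Bigm|\sum w_{(1)}\otimes\La(w_{(2)};-1)=w\otimes1\Bigr\}.
\end{align*}
Neither definition involves a choice.

\begin{mainthm}\leavevmode
\begin{enumerate}
\item[\rm(i)] $\fP$ is a graded Hopf subalgebra of $(\fH,\sh,\dec)$, and
\begin{align*}
 \sum_{k\geq0}\dim\fP_k\,T^k=\frac{1-T^2}{(1-T-T^2)^2}
 =1+2T+4T^2+8T^3+15T^4+28T^5+\cdots.
\end{align*}
\item[\rm(ii)] For $N=1,2,6$, the algebra homomorphism
\begin{align*}
 \fF\longrightarrow\cH_N,\qquad w\longmapsto\Lm(w;z_N)
\end{align*}
is surjective. In particular, $\La(\,\cdot\,;z_N)\colon\fP\to\cA_N$ is a
surjective homomorphism of Hopf algebras.
\item[\rm(iii)] For $N=2,6$, the map $\fF\to\cH_N$ is bijective. Hence there
is a canonical isomorphism of graded algebras $\cH_2\cong\cH_6$.
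\item[\rm(iv)] For each word $w$ in $x$ and $yx$, exactly one
$\widetilde w\in\fF$ differs from $w$ by a combination of words containing
$yy$. The coefficients of $\widetilde w-w$ lie in $2\ZZ_{(2)}$, and the
$\widetilde w$ form a basis of $\fF$.
\end{enumerate}
\end{mainthm}

So every multiple zeta value, Euler sum and multiple Deligne value is a value
of a function satisfying \eqref{eq:dec}, even though $\fP$ is an
exponentially small part of $\fH$. Part~(ii) strengthens the generation
theorems of Brown and Deligne, which we do not use. Part~(iii) explains the
two Fibonacci sequences: they count the same functions, evaluated at two
points. The theorem has two limitations. It gives no closed formula for
$\widetilde w$, and for the complex numbers themselves it only yields
spanning statements.

In Section~\ref{sec:words}, we identify $\fP$ with the dual of an algebra
with two generators and one relation in each even weight $\geq4$. The
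Golod--Shafarevich inequality bounds its Hilbert series from below by the
series in~(i). In Section~\ref{sec:proof}, we obtain everything else from two
elements of a Galois group and their commutators, acting on the pro-$2$
fundamental group. The idea of producing generators in all weights by repeated
commutators with a lift of a cyclotomic element appears, for odd primes, in
the work of Ihara \cite{Ihara02} and Sharifi \cite{Sharifi}. The closest
earlier work is the proof of the Deligne--Drinfeld conjecture by OpenAI
\cite{OpenAI}, in the form given by Willwacher \cite{Willwacher}. From there
we take the module $\cR/\cK$ of Lemma~\ref{lem:mod2} and the observation that
the Galois derivations act trivially on it. For $N=1$, our recursion modulo
$2$ is the one in \cite{Willwacher}.

Section~\ref{sec:derivations} contains three applications: two derivations of
weight one which generate the Galois action on $\cH_2$ and $\cH_6$, a
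canonical choice of the first isomorphism in \eqref{eq:alphabet}, and a
degeneration theorem for mixed Tate motives. Section~\ref{sec:examples} lists
examples.

\section{Split words}\label{sec:words}

Let $\cU=\QQ\langle X,Y\rangle$ be the graded dual of $\fH$. Its product is
concatenation, and $X,Y$ are primitive. Set
$\mathsf U_N=\operatorname{Spec}\cA_N$. By \eqref{eq:alphabet}, its graded Lie
algebra $\fg_N$ is free on elements $\sigma_k$ of degree $k\in E_N$, and the
enveloping algebra $U(\fg_N)$ is the graded dual of $\cA_N$.

We recall the following from \cite[Sections~4 and~5]{DG}. Let $z=z_N$, or let
$z=-1$ and $N=2$. The de Rham fundamental group of
$\mathbb P^1\setminus\{0,1,\infty\}$ at $0$ and the torsor of paths from $0$
to $z$ both consist of the group-like series in $X,Y$. An element
$\gamma\in\mathsf U_N$ acts on the group by an algebra automorphism which only
depends on its image in $\mathsf U_1$. It acts on the torsor by
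$F\mapsto c_z(\gamma)\gamma(F)$, where the coefficient of $w$ in $c_z$ is the
function $\La(w;z)$. We have
\begin{align}\label{eq:action}
 \gamma(X)=X,\qquad
 \gamma(Y)=c_1(\gamma)^{-1}Yc_1(\gamma),\qquad
 c_z(\gamma\gamma')=c_z(\gamma)\,\gamma(c_z(\gamma')).
\end{align}
The first action is dual to $\Delta_0$, and the second one to
\eqref{eq:coaction}. Write $D_\sigma$ for the derivation of $\cU$ induced by
$\sigma\in\fg_1$. Let $\cI$ be the two-sided ideal generated by the Lie
polynomials $D_{\sigma_k}(Y)$, $k\in E_1$. Then $\cQ=\cU/\cI$ is the
enveloping algebra of a graded Lie algebra $\fq$.

\begin{lem}\label{lem:dual}
We have $\fP=\cI^\perp$, and $\mathsf U_N$ acts trivially on $\cQ$. The map
$\La(\,\cdot\,;z)\colon\fP\to\cA_N$ is a homomorphism of Hopf algebras.
\end{lem}

\begin{proof}
Dualizing \eqref{eq:split}, we see that $w$ is split if and only if it
annihilates the span $\cI'$ of all $uD_\sigma(u')$ with $u,u'\in\cU$ and
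$\sigma\in\fg_1$. The derivations with image in $\cI$ form a Lie algebra which
contains every $D_{\sigma_k}$. Hence $\cI'\subset\cI$, and the action on $\cQ$
is trivial. Conversely, $uD_\sigma(Y)u'=uD_\sigma(Yu')-uYD_\sigma(u')$ lies in
$\cI'$. Finally, \eqref{eq:action} shows that $c_z$ is a group homomorphism
modulo $\cI$.
\end{proof}

Let $\psi_z\colon U(\fg_N)\to\cQ$ be the dual homomorphism, and let
$\cB_z\subset\cU$ be the preimage of its image. This is a graded subalgebra
containing $\cI$. By definition,
\begin{align*}
 \fF=\cL^\perp,\qquad\text{where}\qquad\cL=\cU\cdot(\cB_{-1})_{>0}.
\end{align*}
As the equalizer of two algebra homomorphisms, $\fF$ is a subalgebra of
$\fP$.

The involution $z\mapsto z/(z-1)$ exchanges $1/2$ and $-1$, and it induces
\begin{align*}
 \iota\colon\cU\to\cU,\qquad X\mapsto X,\quad Y\mapsto X-Y.
\end{align*}
It changes the tangent vector at $0$ by a sign, which does not affect the
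action of $\mathsf U_N$, since $\log^{\mathfrak a}(-1)=0$. By functoriality,
\begin{align}\label{eq:iota}
 \iota(\cI)=\cI,\qquad\psi_{-1}=\iota\circ\psi_{1/2},\qquad
 \cB_{-1}=\iota(\cB_{1/2}).
\end{align}

We write $H_V$ for the Hilbert series of a graded space $V$ and compare series
coefficientwise. Set
\begin{align*}
 H_\fF^\circ=\frac1{1-T-T^2},\qquad
 H^\circ=H_\fF^\circ\cdot H_{U(\fg_2)}=\frac{1-T^2}{(1-T-T^2)^2}.
\end{align*}

\begin{lem}\label{lem:GS}
We have $H_\cQ\geq H^\circ$.
\end{lem}

\begin{proof}
This is the argument of Golod and Shafarevich \cite{GS}. The presentation of
$\cQ$ gives an exact sequence
$\bigoplus_{k\in E_1}\cQ(-k-1)\to\cQ(-1)^2\to\cQ\to\QQ\to0$, and therefore
\begin{align*}
 H_\cQ\cdot\Bigl(1-2T+\frac{T^4}{1-T^2}\Bigr)\geq1.
\end{align*}
Since $(1-2T)(1-T^2)+T^4=(1-T-T^2)^2$, the second factor is $1/H^\circ$. Now
multiply by $H^\circ$, whose coefficients are nonnegative.
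\end{proof}

The opposite inequality will come from characteristic $2$. Let
$\cR=\FF_2\langle X,Y\rangle$, and set
\begin{align*}
 Z=X+Y,\qquad C=[X,Y]=[Z,Y].
\end{align*}
In $\cR$ we have $\ad_u^2=\ad_{u^2}$. In particular, $[Y,C]=[Y^2,Z]$ lies in
the two-sided ideal $(Y^2)$. Let $\cJ\subset(Y^2)$ be the two-sided ideal
generated by
\begin{align*}
 r_j=\bigl[Y^2,\ad_C^j(Z^2)\bigr]\qquad(j\geq0),
\end{align*}
and let $\cK$ be the left ideal $(Y^2)+\cR Y$. The words in $X$ and $YX$ form
a basis of $\cR/\cK$, so its Hilbert series is $H_\fF^\circ$.

\begin{lem}\label{lem:mod2}\leavevmode
\begin{enumerate}
\item[\rm(i)] The words in $X,C$ form a basis of $\cR/\cK$, and so do the
words in $Z,C$.
\item[\rm(ii)] We have $\cK=\cJ+\sum_{m\geq0}\cR\ad_C^m(Y)$.
\item[\rm(iii)] We have $H_{\cR/\cJ}\leq H^\circ$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $[Y,X]=C$ and $[Y,C]\in(Y^2)$, the span of the words in $X,C$ inside
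$\cR/\cK$ is stable under $X$ and $Y$. It is therefore everything, and
counting gives the first basis. The automorphism $X\mapsto Z$, $Y\mapsto Y$
gives the second. This proves~(i).

In (ii), the right-hand side is contained in $\cK$. Let $M$ be the quotient of
$\cR$ by the right-hand side, and let $v\in M$ be the class of $1$. From
$YC^m=\sum_i\binom miC^{m-i}\ad_C^i(Y)$ we get
\begin{align}\label{eq:YC}
 YC^mv=0\qquad(m\geq0).
\end{align}
It remains to show that $Y^2M_n=0$ for all $n$. For $n=0$ this follows from
\eqref{eq:YC}. Let $n\geq1$, and assume the claim in smaller degrees. Then
every element of $(Y^2)$ of degree at most $n+1$ kills $v$. So $M_n$ is
spanned by the vectors $uv$, where $u$ is a word in $Y,Z$ which ends in $Z$
and does not contain $YY$. By induction, $Y^2$ kills $YM_{n-1}$. We may
therefore assume that $u$ begins with $Z$, so that
\begin{align*}
 u=(ZY)^jZ^2u'\qquad\text{or}\qquad u=(ZY)^jZ.
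\end{align*}
Every word in $C^j-(ZY)^j$ begins with $Y$ or contains $YY$, and so we may
replace $(ZY)^j$ by $C^j$. In the first case, the relations $r_i$ and the
induction hypothesis give
\begin{align*}
 Y^2C^jZ^2u'v=\sum_i\binom jiY^2\ad_C^i(Z^2)\,C^{j-i}u'v
 =\sum_i\binom ji\ad_C^i(Z^2)\,Y^2C^{j-i}u'v=0.
\end{align*}
In the second case, $[Y,C^j]Z\in(Y^2)$ has degree $n+1$. Hence
$YC^jZv=C^jYZv=C^{j+1}v$, and $Y^2C^jZv=0$ by \eqref{eq:YC}. This proves~(ii).

By (ii) and induction on the degree, a basis of $\cR/\cK$ generates $\cR/\cJ$
as a right module over the algebra generated by the $\ad_C^m(Y)$. These
elements have the degrees $1,3,5,\dots$, and (iii) follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $G$ be the absolute Galois group of $\QQ(\xi)$. Its $2$-adic cyclotomic
character $\chi\colon G\to\ZZ_2^\times$ is surjective. Let $\Gamma$ be the
geometric pro-$2$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ at
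our base point. It is freely generated by the standard loops $\alpha$ and
$\beta$ around $0$ and $1$. Let $\Gamma_3$ be the third term of its lower
central series. For the path $p$ from $0$ to $z=z_N$ and $\gamma\in G$, set
$\varphi_z(\gamma)=p^{-1}\gamma(p)\in\Gamma$. Then
$\varphi_z(\gamma\gamma')=\varphi_z(\gamma)\,\gamma(\varphi_z(\gamma'))$. We
need three standard facts.

\begin{enumerate}
\item[(G1)] We have $\gamma(\alpha)=\alpha^{\chi(\gamma)}$ and
$\gamma(\beta)=\varphi_1(\gamma)^{-1}\beta^{\chi(\gamma)}\varphi_1(\gamma)$,
where
\begin{align*}
 \varphi_1(\gamma)\equiv
 (\alpha\beta\alpha^{-1}\beta^{-1})^{\pm(\chi(\gamma)^2-1)/24}
 \pmod{\Gamma_3}.
\end{align*}
See \cite{Ihara90} and \cite[Section~4]{Drinfeld}. The congruence is the
degree two part of the hexagon relation.
\item[(G2)] In the abelianization of $\Gamma$, the exponents of $\alpha$ and
$\beta$ in $\varphi_z(\gamma)$ are, up to sign, the Kummer cocycles of $z$ and
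$1-z$. For $z=\xi$, both are therefore $\pm(\chi(\gamma)-1)/6$. For $z=1/2$,
both are even if $\gamma$ fixes $\sqrt2$, i.e., if
$\chi(\gamma)\equiv\pm1\bmod8$, and otherwise both are odd.
\item[(G3)] The $2$-adic realization of the motivic fundamental groupoid is
the unipotent completion of the \'etale one, with its Galois action
\cite{Deligne89,DG}. Choose an isomorphism between the $2$-adic fibre functor
and the canonical one over $\QQ_2$. After scaling it and orienting the loops
suitably, $\Gamma$ becomes a group of units of
$\widehat\cU=\QQ_2\langle\!\langle X,Y\rangle\!\rangle$, with
$\alpha=1+X+\cdots$ and $\beta=1+Y+\cdots$. The group $G$ acts through
$(\mathsf U_N\rtimes\mathbb G_m)(\QQ_2)$, where $\mathbb G_m$ acts by the
grading, and $\ker\chi$ maps to $\mathsf U_N(\QQ_2)$. The path $p$ becomes a
series $u_z$ with constant term $1$, and
\begin{align}\label{eq:comparison}
 \varphi_z(\gamma)=u_z^{-1}c_z(\gamma)\,\gamma(u_z).
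\end{align}
Here $c_z$ is extended by $c_z(\gamma\lambda)=c_z(\gamma)$ for
$\lambda\in\mathbb G_m$.
\end{enumerate}

For a graded subspace $V\subset\cU$, let $\widehat V\subset\widehat\cU$ be the
completion of $V\otimes\QQ_2$. For a subspace $W\subset\widehat\cU$, let
$\gr W$ be the span of the lowest homogeneous terms of its elements. Set
\begin{align*}
 W_z=u_z^{-1}\widehat\cB_zu_z,\qquad
 \widetilde\gamma(F)=\varphi_z(\gamma)\,\gamma(F)\,\varphi_z(\gamma)^{-1}.
\end{align*}
The algebra $W_z$ contains $\widehat\cI$, and $\gr W_z=\cB_z\otimes\QQ_2$.

\begin{lem}\label{lem:stable}
For every $\gamma\in G$, we have $\gamma(\widehat\cI)\subset\widehat\cI$ and
$\widetilde\gamma(W_z)\subset W_z$. If $\chi(\gamma)=1$, then
$\gamma(\beta)-\beta\in\widehat\cI$ and $\varphi_z(\gamma)\in W_z$.
\end{lem}

\begin{proof}
The spaces $\cI\subset\cB_z$ are graded, and $\mathsf U_N$ acts trivially
modulo $\cI$. So their completions are stable under $G$, and $\gamma$ is the
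identity modulo $\widehat\cI$ if $\chi(\gamma)=1$. Moreover, $c_z(\gamma)$ is
a unit of $\widehat\cB_z$. The claims now follow from \eqref{eq:comparison},
which gives
$\widetilde\gamma(u_z^{-1}Fu_z)=u_z^{-1}c_z(\gamma)\gamma(F)c_z(\gamma)^{-1}u_z$.
\end{proof}

We will reduce modulo $2$ with respect to two lattices. For $e\in\{0,1\}$, set
\begin{align*}
 \Lambda_e=\ZZ_2\bigl\langle\!\bigl\langle
 2^{-e}(\alpha-1),\,2^{-e}(\beta-1)\bigr\rangle\!\bigr\rangle
 \subset\widehat\cU.
\end{align*}
Both contain $\Gamma$ and are stable under $G$. We identify
$\Lambda_e/2\Lambda_e$ with $\FF_2\langle\!\langle X,Y\rangle\!\rangle$ by
sending the two generators to $X$ and $Y$. Let $\ini_e(W)\subset\cR$ be the
span of the lowest terms of the reductions of the elements of
$W\cap\Lambda_e$. If $W$ is an ideal or a subalgebra, then so is $\ini_e(W)$.
For a graded subspace $V\subset\cU$, let $\overline V\subset\cR$ be the
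reduction of $V\cap\ZZ_{(2)}\langle X,Y\rangle$. It has the same Hilbert
series as $V$. In general, reduction does not commute with taking lowest
terms, but it does when the dimensions leave no room.

\begin{lem}\label{lem:lattice}
Suppose that $\gr W=V\otimes\QQ_2$ and $H_{\ini_e(W)}\geq H_V$. Then
$\ini_e(W)=\overline V$. If $e=0$, we also have $\overline V\subset\ini_1(W)$.
\end{lem}

\begin{proof}
For each $j$, choose elements $b_{j,i}\in W\cap\Lambda_e$ such that the lowest
terms of their reductions form a basis of $\ini_e(W)_j$. Denote by
$W^{(n)}$ and $\Lambda^{(n)}$ the images of $W$ and $\Lambda_e$ modulo terms
of degree $>n$. Then $\dim W^{(n)}=\sum_{j\leq n}\dim V_j$. The $b_{j,i}$ with
$j\leq n$ are linearly independent in $\Lambda^{(n)}/2\Lambda^{(n)}$, and
there are at least $\dim W^{(n)}$ of them. Hence they form a $\ZZ_2$-basis of
$W^{(n)}\cap\Lambda^{(n)}$, and $H_{\ini_e(W)}=H_V$.

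The image of $b_{n,i}$ in $W^{(n-1)}\cap\Lambda^{(n-1)}$ is divisible by $2$.
After subtracting twice a $\ZZ_2$-linear combination of the $b_{j,i'}$ with
$j<n$, we may assume that $b_{n,i}$ has no terms of degree $<n$. Its reduction
is unchanged, and the lowest term of this reduction now visibly lies in
$\overline V_n$. Thus $\ini_e(W)\subset\overline V$, and equality follows from
the dimensions. If $e=0$, then $2^{-n}b_{n,i}$ lies in $\Lambda_1$ and reduces
to the same lowest term.
\end{proof}

Choose $s,h\in G$ with $\chi(s)=-1$ and $\chi(h)=5$, and set
$g=shs^{-1}h^{-1}$. Then $g$ and $s^2$ lie in $\ker\chi$. If an operator
$\rho$ on $\Lambda_0/2\Lambda_0$ is such that $\rho-1$ raises degrees by at
least $d$, we call the part of $\rho-1$ of degree exactly $d$ its
\emph{$d$-symbol}. By (G1), the $1$-symbol of $s$ and the $2$-symbol of $h$
are the derivations $\delta$ and $\Theta$ of $\cR$ given by
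\begin{align*}
 \delta(X)=X^2,\quad\delta(Y)=Y^2,\qquad\qquad
 \Theta(X)=0,\quad\Theta(Y)=[Y,C].
\end{align*}
Observe that $\Theta(\cR)\subset(Y^2)$.

\begin{lem}\label{lem:elements}
There is an $\varepsilon\in\FF_2$ such that in $\Lambda_0/2\Lambda_0$, up to
terms of higher degree,
\begin{align*}
 \varphi_1(h)&=1+C,&
 \varphi_1(g)&=1+[Z,C],\\
 \varphi_{1/2}(h^2g)&=1+C,&
 \varphi_{1/2}(g)&=1+X^2+Y^2,\\
 \varphi_\xi(h)&=1+X^2+Y^2+\varepsilon C,&
 \varphi_\xi(g)&=1+[X,C],&
 \varphi_\xi(s^2)&=1+C.
\end{align*}
\end{lem}

\begin{proof}
The operators $\rho_\gamma(F)=\varphi_z(\gamma)\gamma(F)$ form a
representation of $G$, and $\rho_\gamma(1)=\varphi_z(\gamma)$. Let $m_u$ be
left multiplication by $u$. By (G1) and (G2), we have the following symbols,
with their degrees in parentheses.
\begin{align*}
 \begin{array}{c|ccc}
 &z=1&z=1/2&z=\xi\\\hline
 \rho_s&\delta\ \ (1)&\delta\ \ (1)&m_Z+\delta\ \ (1)\\
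 \rho_h&m_C+\Theta\ \ (2)&m_Z\ \ (1)&
 m_{X^2+Y^2+\varepsilon C}+\Theta\ \ (2)
 \end{array}
\end{align*}
The symbol of a group commutator is the commutator of the symbols, the symbol
of a square is the square of the symbol, and symbols of the same degree add
under composition. We evaluate at $1$ and use $\delta(C)=[Z,C]$.

For $z=1$, the element $g$ gives $\delta(C)=[Z,C]$. For $z=1/2$, it gives
$\delta(Z)=X^2+Y^2$, while $h^2$ gives $Z^2=X^2+Y^2+C$. For $z=\xi$, the
element $s^2$ gives $Z^2+\delta(Z)=C$, and $g$ gives
\begin{align*}
 (\ad_Z+\delta)(X^2+Y^2+\varepsilon C)+\Theta(Z)=[Z,C]+[Y,C]=[X,C].
\end{align*}
This proves all the formulas.
\end{proof}

\begin{prop}\label{prop:ideal}
We have $H_\cQ=H^\circ$ and
$\overline\cI=\cJ=\ini_0(\widehat\cI)\subset\ini_1(\widehat\cI)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:stable}, the ideal $\ini_0(\widehat\cI)$ is stable under
$\Theta$. It contains the lowest term of the reduction of $g(\beta)-\beta$,
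which by (G1) and Lemma~\ref{lem:elements} is
\begin{align*}
 [Y,[Z,C]]=[Y,[Y,Z^2]]=r_0.
\end{align*}
Being an ideal, it is also stable under $\Theta'=\Theta+\ad_{C+Y^2}$. We have
$\Theta'(Y)=0$ and $\Theta'(Z)=[C,Z]$, and hence $\Theta'(C)=r_0$. It follows
that $\Theta'(r_j)\equiv r_{j+1}$ modulo the ideal generated by $r_0$. By
induction, $\cJ\subset\ini_0(\widehat\cI)$.

Lemmas~\ref{lem:GS} and~\ref{lem:mod2} give
$H_{\cR/\cJ}\leq H^\circ\leq H_\cQ$, so that $H_\cJ\geq H_\cI$. Thus
Lemma~\ref{lem:lattice} applies to $\widehat\cI$, and all these inequalities
are equalities.
\end{proof}

\begin{prop}\label{prop:points}
Let $z=z_N$. There are elements $p_k\in\cR$ of degree $k\in E_N$ whose
monomials are linearly independent modulo $\cK$ and span $\overline\cB_z$
modulo $\cJ$. For $N=2$, we can take $p_{2m+1}=\ad_C^m(Z)$.
\end{prop}

\begin{proof}
We will find elements $p_k\in\ini_e(W_z)$, with $e$ depending on $N$, such that
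\begin{align}\label{eq:pk}
 p_k\equiv
 \begin{cases}
 \ad_C^{(k-1)/2}(Z)&\text{if }N=1,2,\\
 \ad_X^{k-2}(C)&\text{if }N=6
 \end{cases}
 \qquad\pmod{(Y^2)}.
\end{align}
This suffices. Indeed, in a free algebra on two letters $a,b$, the elements
$\ad_a^j(b)$ generate a free subalgebra, because their leading words $a^jb$
do. By Lemma~\ref{lem:mod2}~(i), the monomials in the $p_k$ are therefore
independent modulo $\cK$, and in particular modulo $\cJ$. The algebra
$\ini_e(W_z)$ contains them, and it contains $\cJ$ by
Proposition~\ref{prop:ideal}. Hence
\begin{align*}
 H_{\ini_e(W_z)}\geq H_\cI+H_{U(\fg_N)}\geq H_{\cB_z}.
\end{align*}
By Lemma~\ref{lem:lattice}, equality holds and
$\ini_e(W_z)=\overline\cB_z$, as required.

We now construct the $p_k$ from Lemmas~\ref{lem:stable}
and~\ref{lem:elements}. For $N=1$, take $e=0$. Then $\ini_0(W_1)$ contains
$p_3=[Z,C]$, and it is stable under the $2$-symbol $\Theta+\ad_C$ of
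$\widetilde h$. Set $p_{k+2}=(\Theta+\ad_C)(p_k)$. Since
$\Theta(\cR)\subset(Y^2)$, we get \eqref{eq:pk}.

For $N=6$, take $e=0$ again. Then $\ini_0(W_\xi)$ contains $p_2=C$ and
$p_3=[X,C]$. It is stable under the $2$-symbol
$\Theta+\ad_{X^2+Y^2+\varepsilon C}$ of $\widetilde h$. Being an algebra
containing $C$, it is also stable under $\ad_C$. Set
$p_{k+2}=(\Theta+\ad_{X^2+Y^2})(p_k)$. Modulo $(Y^2)$ this operator is
$\ad_X^2$, and we get \eqref{eq:pk}.

For $N=2$, take $e=1$. Consider an element
$\omega\equiv\alpha^{2a}\beta^{2b}(\alpha\beta\alpha^{-1}\beta^{-1})^c
\bmod\Gamma_3$ of $\Gamma$, with $a,b,c\in\ZZ_2$. In $\Lambda_0/2\Lambda_0$ it
equals $1+aX^2+bY^2+cC$ up to terms of degree $\geq3$. On the other hand,
$\omega\in1+4\Lambda_1$, and
\begin{align*}
 \tfrac14(\omega-1)=a(X+X^2)+b(Y+Y^2)+cC
 \qquad\text{in }\Lambda_1/2\Lambda_1.
\end{align*}
Set $h'=h^2g$. By Lemma~\ref{lem:elements}, we obtain
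\begin{align}\label{eq:quarter}
 \tfrac14\bigl(\varphi_{1/2}(g)-1\bigr)=Z+X^2+Y^2,\qquad
 \tfrac14\bigl(\varphi_{1/2}(h')-1\bigr)=C
 \qquad\text{in }\Lambda_1/2\Lambda_1.
\end{align}
We have $\chi(h')=25$, and $(25^2-1)/24$ is even. So (G1) gives
$\varphi_1(h')\in1+8\Lambda_1$. Since $\alpha^8,\beta^8\in1+16\Lambda_1$ and
$\beta\in1+2\Lambda_1$, it follows that $h'$ fixes $\alpha$ and $\beta$ modulo
$16\Lambda_1$. Thus $h'$ is the identity on $\Lambda_1/8\Lambda_1$. By
\eqref{eq:quarter}, the operator $\frac14(\widetilde{h'}-1)$ then preserves
$W_{1/2}\cap\Lambda_1$ and reduces to $\ad_C$. Applying it $m$ times to the
first element in \eqref{eq:quarter} gives the lowest term
$p_{2m+1}=\ad_C^m(Z)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part~(i) follows from Lemma~\ref{lem:dual} and Proposition~\ref{prop:ideal}.

Modulo $2$, the involution $\iota$ exchanges $Y$ and $Z$ and fixes $C$. By
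\eqref{eq:iota} and Propositions~\ref{prop:ideal} and~\ref{prop:points},
\begin{align}\label{eq:minus-one}
 \overline\cB_{-1}=\cJ+\FF_2\langle\ad_C^m(Y)\mid m\geq0\rangle.
\end{align}
Lemma~\ref{lem:mod2}~(ii) gives $\cK\subset\overline\cL$, and hence
$H_{\cU/\cL}\leq H_\fF^\circ$. A basis of $\cU/\cL$ generates $\cQ$ as a right
module over $U(\fg_2)$ via $\psi_{-1}$. Therefore
\begin{align*}
 H^\circ=H_\cQ\leq H_{\cU/\cL}\cdot H_{U(\fg_2)}\leq H^\circ,
\end{align*}
and we conclude that
\begin{align}\label{eq:L-bar}
 H_\fF=H_{\cU/\cL}=H_\fF^\circ,\qquad\overline\cL=\cK.
\end{align}

Let $z=z_N$. The reduction of $\cB_z+\cL$ contains $\overline\cB_z+\cK$. By
\eqref{eq:L-bar} and Proposition~\ref{prop:points}, the image of $\cB_z$ in
$\cU/\cL$ thus has Hilbert series at least $H_{U(\fg_N)}$. In other words,
\begin{align}\label{eq:injective}
 U(\fg_N)\overset{\psi_z}{\longrightarrow}\cQ\longrightarrow\cU/\cL
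 \quad\text{is injective.}
\end{align}
Dually, $\fF$ maps onto $\cA_N=\cH_N/t_N\cH_N$. To obtain (ii) by induction on
the weight, it suffices to find $t_N$ in the image of the algebra $\fF$. Since
$\log^{\mathfrak a}(-1)=0$, the element $\psi_{-1}(\sigma_1)$ is a nonzero
multiple of $Y$. So $\cL\supset\cU Y$, with equality in degrees $\leq2$, and
$x,xx,yx\in\fF$. The elements
\begin{align*}
 \Lm(yx;1),\qquad\Lm(yx+xx;1/2),\qquad\Lm(x;\xi)
\end{align*}
vanish in $\cA_1$, $\cA_2$ and $\cA_6$, respectively. For the outer two this
holds for weight reasons. For the middle one it holds because
$\psi_{1/2}(\sigma_1)$ is a multiple of $X-Y$, and $yx+xx$ annihilates
$(X-Y)^2$. They are therefore rational multiples of $t_N$, and they are nonzero
since their periods are $-\pi^2/6$, $-\pi^2/12$ and $\pi i/3$. This
proves~(ii).

Part~(iii) follows from (ii), because $\fF$, $\cH_2$ and $\cH_6$ have the same
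Hilbert series.

Finally, by \eqref{eq:L-bar} the words in $X$ and $YX$ form a basis of the
image of $\ZZ_{(2)}\langle X,Y\rangle$ in $\cU/\cL$. All other words are
divisible by $2$ in this lattice, and those ending in $Y$ are zero. The dual
basis of $\fF$ is the one in~(iv).
\end{proof}

\section{Two derivations of weight one}\label{sec:derivations}

We now reformulate the theorem in terms of $\fq$, the largest quotient of the
free Lie algebra on $X,Y$ on which $\mathsf U_1$ acts trivially. The equality
$H_\cQ=H^\circ$ says that its relations are strongly free in the sense of
Anick \cite{Anick}. The square in the denominator of $H^\circ$ has the
following meaning.

\begin{prop}\label{prop:decomposition}
The homomorphisms $\psi_1,\psi_{1/2},\psi_{-1},\psi_\xi$ are injective, and as
vector spaces
\begin{align*}
 \fq=\psi_{1/2}(\fg_2)\oplus\QQ[X,Y]\oplus\psi_{-1}(\fg_2)
 =\psi_\xi(\fg_6)\oplus\QQ X\oplus\psi_{-1}(\fg_2).
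\end{align*}
Here $\QQ[X,Y]$ denotes the line spanned by the commutator.
\end{prop}

\begin{proof}
Injectivity follows from \eqref{eq:injective} and \eqref{eq:iota}. By
\eqref{eq:injective}, the outer summands intersect trivially. The sums are
then direct, because $\fg_2$ vanishes in degree $2$, $\fg_6$ vanishes in
degree $1$, and $\psi_{-1}(\sigma_1)\in\QQ Y$. They exhaust $\fq$ by the
Poincar\'e--Birkhoff--Witt theorem, since
$H_{U(\fg_2)}/(1-T^2)=H_{U(\fg_6)}/(1-T)=H_\fF^\circ$.
\end{proof}

For $\sigma\in\fg_N$, let
$\partial_\sigma=(\sigma\otimes\operatorname{id})\circ\Delta$ be the
corresponding motivic derivation of $\cH_N$. For a letter $a\in\{x,y\}$, let
$a^{-1}w$ be obtained from a word $w$ by deleting its first letter if this
letter is $a$, and let it be $0$ otherwise.

\begin{thm}\label{thm:derivations}
For $N=2,6$, the formula
\begin{align*}
 \partial_a\Lm(w;z_N)=\Lm(a^{-1}w;z_N)\qquad(w\in\fF,\ a\in\{x,y\})
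\end{align*}
defines two derivations of $\cH_N$ which lower the weight by one. Their common
kernel is $\QQ$, every motivic derivation is a Lie polynomial in $\partial_x$
and $\partial_y$, and the isomorphism $\cH_2\cong\cH_6$ commutes with both.
\end{thm}

\begin{proof}
The maps $w\mapsto a^{-1}w$ are derivations of $\fH$ with common kernel $\QQ$.
They are dual to left multiplication by $X$ and $Y$, so they preserve
$\fF=\cL^\perp$. We transport them to $\cH_N$ by part~(iii) of the Main
Theorem. By \eqref{eq:dec}, the derivation $\partial_\sigma$ corresponds to
the dual of left multiplication by the Lie polynomial $\psi_{z_N}(\sigma)$.
\end{proof}

The decomposition also singles out generators. For $N=2,6$, let
$\pr\colon\fq_{\geq3}\to\fg_N$ be the projection onto the first summand in
Proposition~\ref{prop:decomposition}, and identify $\fg_N$ with this summand.

\begin{prop}\label{prop:generators}
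The Lie algebras $\fg_2$ and $\fg_6$ are freely generated by the elements
\begin{align*}
 \tau_1=X-Y,\quad\tau_{k+2}=\pr\bigl[[X,Y],\tau_k\bigr]
 \qquad\text{and}\qquad
 \tau_2=[X,Y],\quad\tau_{k+1}=\pr[X,\tau_k],
\end{align*}
respectively. The images of $\tau_3,\tau_5,\ldots\in\fg_2$ freely generate
$\fg_1$.
\end{prop}

\begin{proof}
Call an element of $\cQ$ integral if it comes from
$\ZZ_{(2)}\langle X,Y\rangle$. It then has a reduction in $\cR/\cJ$. Let
$q\in\fq_{\geq3}$ be integral and homogeneous, and write $q=q'+q''$ with
$q'=\pr q$. Suppose that $q'$ is not integral. Then for some $j\geq1$, the
elements $2^jq'$ and $-2^jq''$ are integral with the same nonzero reduction.
This reduction lies in $\overline\cB_{z_N}/\cJ$ and in $\cK/\cJ$, which
contradicts Proposition~\ref{prop:points}. So $q'$ and $q''$ are integral, and
by \eqref{eq:minus-one} the reduction of $q''$ lies in $(Y^2)$.

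By induction, the $\tau_k$ are integral and their reductions satisfy
\eqref{eq:pk}. Their monomials are thus linearly independent, and by counting
they form a basis of $U(\fg_N)$. The last claim holds because $\fg_1$ is the
quotient of $\fg_2$ by the ideal generated by $\tau_1$.
\end{proof}

This fixes the first isomorphism in \eqref{eq:alphabet} for all three levels
without a choice. For $N=1$, other normalizations are known, through the
Hoffman basis \cite{Brown-depth} or through orthogonality \cite{Dorigoni}.

Our last application is geometric. By a motivic local system on
$\mathbb P^1\setminus\{0,1,\infty\}$, we mean a mixed Tate motive over $\ZZ$,
its fibre at $0$, with an action of the motivic fundamental group. Its fibre
at $z$ is the twist by the torsor of paths from $0$ to $z$.

\begin{prop}\label{prop:degeneration}
Every mixed Tate motive over $\cO_N$ embeds into the fibre at $z_N$ of a
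motivic local system whose fibre at $0$ is a direct sum of Tate motives
$\QQ(n)$.
\end{prop}

\begin{proof}
A finite-dimensional graded $\cQ$-module with trivial $\mathsf U_1$-action is
such a local system. Its fibre at $z_N$ is the same graded space, on which
$\fg_N$ acts through $\psi_{z_N}$. A motive over $\cO_N$ is a
finite-dimensional graded $\fg_N$-module $M$. Since $\cQ$ is free over
$U(\fg_N)$, the module $M$ embeds into $\cQ\otimes_{U(\fg_N)}M$, and hence
into its quotient by all elements of sufficiently high degree.
\end{proof}

\begin{rem}
Part~(ii) of the Main Theorem does not extend to other rings. Let $\cO$ be the
ring of $S$-integers of a number field with $r_1$ real and $r_2$ complex
places, let $z,1-z\in\cO^\times$, and suppose that $\La(\,\cdot\,;z)$ maps
$\fP$ onto the Hopf algebra of mixed Tate motives over $\cO$. By part~(i), the
generating series of the alphabet of $\cO$ is then at most $1$ at
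$T=(\sqrt5-1)/2$. This reads
\begin{align*}
 (r_1+2r_2+|S|-1)\,T+(r_1+r_2)\,T^2\leq1,
\end{align*}
where $S$ consists of finite places. It leaves $\ZZ$, the rings $\ZZ[1/p]$ and
the rings of integers of imaginary quadratic fields. Among these, only
$\ZZ[1/2]$ and $\ZZ[\xi]$ contain such a point $z$.
\end{rem}

\section{Examples in low weight}\label{sec:examples}

Normalize $\sigma_3$ by $\sigma_3(\zeta^{\mathfrak a}(3))=1$, and write
$C=[X,Y]$ over $\QQ$ as well. The classical trilogarithm values give
\begin{align*}
 \psi_1(\sigma_3)&=[X-Y,C],&\psi_{1/2}(\sigma_3)&=\tfrac18[7X-Y,C],\\
 \psi_\xi(\sigma_3)&=\tfrac13[X-2Y,C],&
 \psi_{-1}(\sigma_3)&=-\tfrac18[6X+Y,C].
\end{align*}
After clearing denominators, these reduce to $[Z,C]$, $[Z,C]$, $[X,C]$ and
$[Y,C]$. This agrees with the elements found in Section~\ref{sec:proof}
without any evaluation.

All words of length at most $3$ are split. In length $4$ there is one
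condition, namely orthogonality to
\begin{align*}
 [Y,\psi_1(\sigma_3)]={}&YYXX-2YXYX+2XYXY-XXYY\\
 &+YYYX-3YYXY+3YXYY-XYYY.
\end{align*}
For example, $\Li_4$ and $\Li_{1,3}-\Li_{1,1,2}$ are split, but $\Li_{1,3}$ is
not.

Up to weight $3$, the algebra $\fF$ is generated by $x$, $yx$ and
$\widetilde{yxx}=yxx+6\,yyx$. Their values follow from
\begin{align*}
 L(yx;z)&=\Li_2(1-z)-\zeta(2),\\
 L(yxx;z)&=\Li_3(z)-\log(z)\Li_2(z)+\tfrac12\log^2(z)\Li_1(z),\\
 L(yyx;z)&=\zeta(3)-\Li_3(1-z)+\zeta(2)\log(1-z).
\end{align*}
Set $\ell=\log2$ and $\kappa=\operatorname{Im}\Li_2(\xi)$, so that $-\kappa$
is the shifted log-sine integral $\mathrm S(2)$ of \cite{Bachmann}. Then we
have the following table.
\begin{align*}
 \renewcommand{\arraystretch}{1.4}
 \begin{array}{c|c|c|c}
 w&L(w;1)&L(w;1/2)&L(w;\xi)\\\hline
 x&0&-\ell&\frac13\pi i\\
 yx&-\frac16\pi^2&-\frac1{12}\pi^2-\frac12\ell^2&
 -\frac5{36}\pi^2-i\kappa\\
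 yxx+6\,yyx&7\zeta(3)&
 \frac{13}8\zeta(3)-\frac12\pi^2\ell-\frac56\ell^3&
 \frac{13}3\zeta(3)+\frac13\pi\kappa-\frac{47}{324}\pi^3i
 \end{array}
\end{align*}
On the motivic lifts, the isomorphism $\cH_2\cong\cH_6$ therefore begins with
\begin{align*}
 \log2\longmapsto-\tfrac13\pi i,\qquad
 \pi^2\longmapsto\tfrac73\pi^2+12i\kappa.
\end{align*}
In particular, it is not the identity on multiple zeta values. We do not know
a formula for $\partial_x$ and $\partial_y$ on an arbitrary Euler sum. Such a
formula would compute the function attached to each Euler sum, and with it
this isomorphism, in all weights.

\end{document}
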